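\documentclass[a4paper,12pt]{article}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[margin=2.4cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\Diff}{Diff}
\newcommand{\id}{\mathrm{id}}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\CC}{\mathcal C}
\newcommand{\Tab}{\mathsf T}
\newcommand{\fw}{\mathsf f}
\newcommand{\bk}{\mathsf b}
\newcommand{\cnt}{\mathsf n}
\newcommand{\eps}{\varepsilon}

\title{On thick attractors of diffeomorphisms of closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An attractor is thick if its Lebesgue measure is positive but not full. Ilyashenko found thick attractors among boundary preserving maps and asked whether they occur for an open set of diffeomorphisms. We answer this question in the affirmative. On every closed manifold of sufficiently large dimension, and in every sufficiently high smoothness class including $C^\infty$, there is an open set of diffeomorphisms whose Milnor and statistical attractors are thick. The invariant boundary of the earlier examples is replaced by an infinitely renormalizable set, which persists because the map cancels the effect of its own perturbations.

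\smallskip
\noindent\textbf{Keywords:} thick attractors, Milnor attractors, skew products, renormalization.
\end{abstract}

\section{Introduction}
\subsection{Thick attractors}
The familiar attractors of smooth diffeomorphisms either have zero volume or fill the phase space. For $C^2$ maps with a uniformly contracted bundle there are general obstructions to anything in between, see~\cite{AP}. Yu.~S.~Ilyashenko discovered that \emph{thick} attractors, those of positive but not full Lebesgue measure, occur for an open set of step skew products whose fiber is a segment and whose fiber maps preserve its boundary~\cite{I1}. He then obtained a quasiopen set of boundary preserving diffeomorphisms with thick attractors~\cite{I2}. For further examples see~\cite{FH}; for non-invertible maps, attractors with interior are known to persist~\cite{V}. He posed the following question, which is recorded in~\cite{Oku,OS}.
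\begin{itemize}
\item Is there an open set of diffeomorphisms with thick attractors?
\end{itemize}
Once the boundary condition is dropped, the results for one-dimensional fibers are negative. The attractor of a typical step skew product with the fiber a segment has zero measure~\cite{KV}. For a generic skew product with the fiber a circle over an Anosov diffeomorphism it has zero measure or is the whole space~\cite{Oku}. Okunev and Shilin~\cite{OS} discuss the question for step skew products with either fiber.

\subsection{The main result}
The definitions are recalled in Section~\ref{s:prelim}.

\begin{thm}\label{t:main}
There are integers $d_0,r_0$ with the following property. Every closed manifold $\mathcal M$ of dimension greater than $d_0$ carries an open set $\mathcal U\subset\Diff^{r_0}(\mathcal M)$, containing $C^\infty$ maps, such that for every $f\in\mathcal U$
\[
0<\Leb(A_{stat}(f))\le\Leb(A_M(f))<\Leb(\mathcal M).
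\]
Moreover, $f$ has a trapping solid torus $U$ and a transitive compact invariant set $\Lambda\subset U$ of positive measure such that $\Lambda\subset\omega_{stat}(x)$ for almost every $x\in U$.
\end{thm}

Thus the answer is positive in $\Diff^r$ for all $r_0\le r\le\infty$. The constants $d_0$ and $r_0$ are large and we do not compute them. We prove nothing about low dimensions or the $C^1$ topology.

\subsection{Plan of the proof}
In Section~\ref{s:reduction} we reduce the theorem to a property of a single fiber map: a set of positive measure is robustly accumulated by holes through which orbits escape.

The inverse of this fiber map is a \emph{machine}. The leading digits of the coordinates store the state of a finite automaton, and the automaton applies elementary maps to the small remainders. After one period the remainders have undergone one step of a slightly larger machine of the same kind. The elementary maps are arranged so that a perturbation does not grow under this renormalization (Sections~\ref{s:words}--\ref{s:renorm}). Hence all nearby maps have infinitely many levels. In Section~\ref{s:holes} a box of initial conditions is passed down through the levels. Each level removes from it a finely spaced family of thin slabs, and the removed measures are summable.

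Several ideas are borrowed. Self-simulation as a source of robustness is due to G\'acs~\cite{Ga}; see also~\cite{DRS}. Cancelling systematic errors by composite sequences of gates is a technique of quantum control~\cite{KhV}. Evaluating formulas by commutators on a few registers comes from~\cite{BC}, and our treatment of errors that see only a few digits resembles the probing model of~\cite{ISW}. The realization of prescribed maps by renormalized iterates is in the spirit of~\cite{T}. The reduction uses the Gorodetski--Ilyashenko strategy~\cite{GI} and a blender~\cite{BD}.

\section{Preliminaries}\label{s:prelim}
\subsection{Milnor and statistical attractors}
The set $\omega_{stat}(x)$ consists of the points all of whose neighborhoods are visited by the orbit of $x$ with positive upper frequency. The \emph{Milnor attractor} $A_M$ is the smallest closed set containing $\omega(x)$ for Lebesgue almost every $x$~\cite{Mil}. The \emph{statistical attractor} $A_{stat}\subset A_M$ is defined in the same way from $\omega_{stat}$. Both lie in the non-wandering set.

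\subsection{Perturbed skew products}\label{s:ph}
Let $Y$ be a cube and let $F(\theta,y)=(p\theta,H_\theta(y))$ be a smooth embedding of $U=S^1\times Y$ into its interior. Assume that $r\ge2$ and $p>\max(1,\sup\|DH_\theta\|)^{r+1}$. We use the following standard facts about diffeomorphisms $f$ that are $C^{r+1}$-close to $F$ on $U$.
\begin{enumerate}
\item[(P1)] The set $U$ is foliated by graphs $\mathcal N_\theta$ over $Y$, close to $\{\theta\}\times Y$, with $f(\mathcal N_\theta)\subset\mathcal N_{p\theta}$. The induced maps $\tilde H_\theta\colon Y\to Y$ are uniformly $C^r$-close to $H_\theta$. The maximal invariant set has a dominated splitting $E^u\oplus E^{cs}$, where $E^u$ is one-dimensional, uniformly expanded and transversal to the fibers (graph transform, \cite{HPS}; compare~\cite{IN}).
\item[(P2)] For almost every $x\in U$ the limit points of the empirical measures of $x$ are Gibbs $u$-states. Their supports are \emph{$u$-saturated}, that is, consist of whole strong unstable leaves (\cite[\S11.2]{BDV}, \cite{CYZ}). Every non-empty compact invariant $u$-saturated set carries an ergodic Gibbs $u$-state (\cite{PS}, \cite[\S11.2]{BDV}).
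\item[(P3)] Holonomies along strong unstable leaves, and their inverses, are absolutely continuous~\cite{BP,PS}.
\end{enumerate}

\section{Reduction to a fiber map}\label{s:reduction}
We use the maximum norm and write points of $\mathbb R^d$ as $(z,X)$ with $z\in\mathbb R$. Let $Y=[-3,3]^d$, and let $\Omega$ be the cube of radius $1/2$ centered at $(2,0)$. A \emph{crossing curve} is a graph $X=\varphi(z)$, $|z|\le1$, with $|\varphi|\le1$ and $|\varphi'|\le1/10$.

\begin{prop}\label{p:fiber}
There is $r$ such that for every large $d$ there is an orientation preserving smooth embedding $H_0\colon Y\to\operatorname{int}\Omega$ with the following property. For every $H$ that is $C^r$-close to $H_0$ there is a set $P\subset Y$ of positive measure such that each neighborhood of each point of $P$ contains $H^j(\gamma)$ for some $j\ge0$ and some crossing curve $\gamma$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{t:main}]
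\emph{The skew product.} Take an embedded circle $c\colon S^1\to\operatorname{int}Y\setminus\Omega$ that meets the box $\{|z|\le1/2,\ |X|\le2.8\}$ exactly in its axis $X=0$, with $c(0)$ outside the box. Join $c(0)$ to the center of $\Omega$ by a path that leaves the circle transversally and afterwards avoids the circle and the box. For large $p$ and $\eps\ll1/p$, start from the family $y\mapsto c(\theta)+\eps y$ and modify it in two places.

Over the part of the axis where $|z|\le1/4$, change only the $X$-component, by linear interpolation, so that for each $\mathbf s\in\{\pm1\}^{d-1}$ there is an arc $J_{\mathbf s}$ of length independent of $p$ on which
\[
H_\theta(z,X)=\bigl(c_z(\theta)+\eps z,\ \tfrac34X+\tfrac13\mathbf s\bigr).
\]
Over $|\theta|<1/(3p)$, move the small cube along the path into $\Omega$, deform it there to $H_0$, and go back, so that $H_\theta=H_0$ near $\theta=0$.

The norms $\|DH_\theta\|$ are bounded independently of $p$, and $H_\theta(Y)\cap H_{\theta'}(Y)=\emptyset$ if $\theta\ne\theta'$ and $p\theta=p\theta'$. So Section~\ref{s:ph} applies to $F$. Place $U$ inside a ball in $\mathcal M$, where $\dim\mathcal M=d+1$. The core circles of $U$ and $F(U)$ are isotopic in this ball. Their framings can be made to agree by inserting, if necessary, one full turn of the small cube. By isotopy extension, $F$ extends to a diffeomorphism of $\mathcal M$. Let $f$ be $C^{r+1}$-close to it.

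\emph{The attractor.} Let $\Lambda$ be the intersection of all non-empty compact invariant $u$-saturated subsets $K\subset U$. Each such $K$ meets every leaf $\mathcal N_\theta$. We claim that $\Lambda$ meets every crossing curve $\gamma$ in every $\mathcal N_\theta$.

Let $\mathbf s$ be the vector of signs of $\varphi(0)$, and choose $\theta_1\in J_{\mathbf s}$ with $p\theta_1=\theta$. Then $\tilde H_{\theta_1}^{-1}(\gamma)$ contains a crossing curve: its $X$-coordinates are at most $0.9$ in absolute value, and its slope is small. Repeating this, we get $\theta_1,\theta_2,\dots$ and a point of $\gamma$ that lies in all the sets $\tilde H_{\theta_1}\cdots\tilde H_{\theta_j}(Y)$. These sets shrink to a point, and each of them meets every $K$. This proves the claim.

Apply Proposition~\ref{p:fiber} to $H=\tilde H_0$. Since $\Lambda$ is closed and invariant, it contains $P\subset\mathcal N_0$. By (P3) and the Fubini theorem, $\Leb(\Lambda)>0$. By (P2), $\Lambda\subset\omega_{stat}(x)$ for almost every $x\in U$. Also by (P2), $\Lambda$ is the support of an ergodic measure, hence transitive. Finally, the non-empty open set $\operatorname{int}U\setminus f(U)$ is wandering, so it is disjoint from $A_M$.
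\end{proof}

The rest of the paper proves Proposition~\ref{p:fiber}.

\section{Words and operations}\label{s:words}
\subsection{Parameters and conventions}
The construction depends on a large integer $\lambda$. The symbol $O(\cdot)$ refers to $\lambda\to\infty$, and its constant may depend on all other parameters. In contrast, $C,C_0,C_1,C_2$ are \emph{absolute} constants, independent of all parameters. The parameters are chosen in the following order:
\[
r=22C_0,\quad k=r+20,\quad n=k+1,\quad m=rn,\quad N=nm,\quad d\ge Cn,\quad s,\quad q,\quad b.
\]
Here $C_0$ is fixed in Section~\ref{s:renorm} and $s$ is large. The odd number $q$ is divisible by $3$ and by the odd parts of the denominators that arise in Lemma~\ref{l:correct}, and $4^b\equiv1\pmod q$. The number $\lambda$ runs through multiples of $b$. Put
\[
\nu=4^{-\lambda},\qquad\delta=\nu^N,\qquad L=\delta^{-1},\qquad h=\delta^2,\qquad\sigma=\delta^{C_1},
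\]
where $C_1\ge4$ is fixed in Lemma~\ref{l:ops}. A quantity is \emph{moderate} if it is $O(\delta^{-C})$ and \emph{negligible} if it is $O(\delta^r)$. To \emph{approximate} a map means to do so with negligible error, derivatives included. This will always be achieved by taking $s$ large. A \emph{coefficient} is a fixed polynomial in $\nu$ over $\mathbb Z[1/2q]$.

A local diffeomorphism $\Phi$ is \emph{$K$-tame} if its derivatives of each positive order are $O(1)$, and the matrix $(D\Phi)^{-1}$ and its derivatives of each order are $O(K)$. Tameness constants multiply under composition. On balls of radius comparable to $\sigma$ we always differentiate with respect to $x/\sigma$. We write $\Phi^*e=(D\Phi)^{-1}\,e\circ\Phi$. A perturbation of a map $g$ is written as $g\circ(\id+e)$, and the vector field $e$ is called a \emph{kick}.

\begin{lem}\label{l:lin}
Let $\Phi_0,\dots,\Phi_t$ be $K$-tame on a ball, with $\|g_i\Phi_{i-1}-\Phi_i\|_{C^r}\le\eta$. Let $e_i\circ\Phi_{i-1}=V_i+V_i'$, where $\|V_i\|_{C^{r+1}}\le\eps$ and $\|V_i'\|_{C^r}\le\eta$. If $t^2K^3(\eps+\eta)$ is small, then on a slightly smaller ball the composition of the maps $g_i\circ(\id+e_i)$ takes $\Phi_0$ to
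\[
\Phi_t\circ\Bigl(\id+\sum_i(D\Phi_{i-1})^{-1}V_i+O_{C^r}\bigl(t^2K^3(\eps^2+\eta)\bigr)\Bigr).
\]
\end{lem}
\begin{proof}
By the implicit function theorem in $C^r$, the equation $\Phi(y+W(y))=\Phi(y)+V(y)$ has a solution $W=(D\Phi)^{-1}V+O(K^3\|V\|_{C^r}^2)$. So in the charts $\Phi_i$ the $i$-th map is $\id+(D\Phi_{i-1})^{-1}V_i+O(K^3(\eps^2+\eta))$. Compose these maps by induction, using $\|u\circ(\id+W)-u\|_{C^r}=O(\|u\|_{C^{r+1}}\|W\|_{C^r})$ for the leading terms.
\end{proof}

\subsection{Letters and operations}
The coordinates of $\mathbb R^d$ are called \emph{registers}. The alphabet $\A$ consists of the identity letter $\iota$, the maps
\[
D_a\colon x_a\mapsto4x_a,\quad E_{ab}\colon x_a\mapsto x_a+x_b,\quad Q\colon x_1\mapsto x_1+x_2x_3,\quad M\colon x_1\mapsto\frac{x_1}{1+x_1},
\]
and their inverses. Registers that are not displayed are unchanged. Adding the unit translations $\tau_a^{\pm1}$ gives the alphabet $\A^+$. Signed permutations of determinant one are words in the $E_{ab}^{\pm1}$, so $Q$ and $M$ can be applied to any registers.

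Words act from right to left, and a \emph{prefix} is the product of the letters applied so far. When we substitute words for maps that they approximate, each completed subword in a prefix is replaced by the map it stands for.

A \emph{count} is one of the integers $\lambda$, $(\nu^{-1}-1)/q$, $L/256$, or $\nu^{-j}$ with $0\le j\le N$. Every count satisfies
\begin{equation}\label{e:count}
\cnt(\lambda+b)=\alpha\,\cnt(\lambda)+\alpha'
\end{equation}
with fixed non-negative integers $\alpha,\alpha'$. Our words are built by concatenating a bounded number of words, by raising a word to a count, and by one conditional rule described below. The nesting depth of these rules will be at most an absolute constant. For instance, the power $\delta^{-C}$ takes $C$ nested rules.

If $x_i$ is within $10\sigma$ of $jh$, where $0\le j<4L$, we say that the register holds the \emph{digit} $j$ and the \emph{remainder} $x_i-jh$. A \emph{flag} is a digit $0$ or $1$. Let $\Tab\colon\mathbb Z^2\to\mathbb Z_{\ge0}$ be a finitely supported \emph{table}, independent of $\lambda$. The following locally constant functions are called \emph{primitives}.
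\begin{itemize}
\item The test $[x_i=c]$, where $c$ is a coefficient, $|c|\le1/100$. It equals $1$ if $|x_i-c|\le10\sigma$, equals $0$ if $|x_i-c|\ge h/2$, and is undefined otherwise.
\item The sums $\sum_{j<\cnt}[x_i=jc]$ and $\sum_{j=1}^{\cnt}\sum_{j'<\cnt}[x_i=(j+j')c]$. Here $c$ is $h$ or $\delta$, and $\cnt$ is a fixed multiple of a count with $\cnt c\le1/100$. They give a threshold test and the value of a digit.
\item The value of $\Tab$ at the digits of two registers.
\end{itemize}

\begin{defin}
An \emph{operation} is a map of one of two kinds:
\begin{itemize}
\item a shear that adds to one register a coefficient times a product of at most three primitives of other registers;
\item a letter of $\A$, applied only when a flag in another register equals $1$.
\end{itemize}
A point of the cube $|x|\le1/100$ is \emph{regular} if all primitives involved are defined at it. An operation is injective on its regular points. We extend it to the $2\sigma$-balls around them by keeping the primitives constant.
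\end{defin}

\begin{lem}\label{l:ops}
For a suitable absolute $C_1$, every operation is approximated on these balls by a word in $\A^+$ that involves at most $16$ registers. Its prefixes have moderate values and are $\delta^{-C}$-tame, and $M^{\pm1}$ is applied only where $1\pm x_1\ge1/4$.

Translations and maps $x_a\mapsto x_a+cx_b$ with given coefficients are approximated on bounded sets by words with bounded $\nu^{-1}$-tame prefixes.
\end{lem}
\begin{proof}
Choose four working registers, one of them the register to be changed. For a function $F$ of the remaining registers let $T_{ab}(F)\colon x_a\mapsto x_a+Fx_b$. Then $T_{ab}(1)=E_{ab}$, the map $T_{ab}(x_i)$ is a copy of $Q$, and
\begin{equation}\label{e:BC}
T_{ab}(F)T_{ab}(F')=T_{ab}(F+F'),\qquad[T_{ab}(F),T_{bc}(F')]=T_{ac}(FF').
\end{equation}
The commutator $[T_{ab}(F),\tau_b]$ is the shear $x_a\mapsto x_a+F$. We have $T_{ab}(1/4)=D_bE_{ab}D_b^{-1}$ and $T_{ab}(\nu)=D_b^\lambda E_{ab}D_b^{-\lambda}$. The power $(\nu^{-1}-1)/q$ of $T_{ab}(\nu+\dots+\nu^s)$ approximates $T_{ab}(1/q)$. This yields all coefficients and proves the last assertion.

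The matrix $\mathsf A(t)=\left(\begin{smallmatrix}2-t^2&-1\\1&0\end{smallmatrix}\right)$, $t=x_i$, is a word acting on $(x_b,x_c)$. If $t=2\sin(\phi/2)$, the upper right entry of $\mathsf A^j$ is $-\sin j\phi/\sin\phi$. Conjugate $E_{ab}$ by $\mathsf A^j$ with $j=\delta^{-3}$, and take the commutator with $E_{ce}$ to isolate this entry. With~\eqref{e:BC} we obtain $T(\kappa)$ and $T(\beta)$ for
\[
\kappa(t)=\delta^3\,\frac{\sin(\delta^{-3}\phi)}{\sin\phi},\qquad\beta=1-(1-\kappa^s)^s.
\]
The polynomial $\kappa$ is $O(1)$ on the complex $\delta^3$-neighborhood of $[-1,1]$. In this neighborhood it is $1+O(\delta)$ for $|t|\le20\sigma$ and $O(\delta)$ for $|t|\ge h/4$. So $\beta(x_i-c)$ approximates $[x_i=c]$.

The sums of tests are obtained by loops that alternate $T(\beta)$ with a translation of $x_i$. The table is obtained by the triple loop
\[
\sum_{j,j',j''<L}[\,j''<\Tab(j,j')\,]\;\beta(x_i-jh)\,\beta(x_{i'}-j'h),
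\]
whose innermost body is executed only when $j''<\Tab(j,j')$. This is the conditional rule mentioned above. Any bound exceeding the size of the table may replace $L$ here.

It remains to make the letters conditional. For $E_{ab}$ and $Q$ we multiply the increment by the flag. For the others put
\[
\varphi_t(x)=M(x+t-1)-\frac{t-1}{t}.
\]
In the coordinate $u=1/x$ we have $M\colon u\mapsto u+1$ and $\varphi_t\colon u\mapsto t^2u+t$. Hence $\varphi_tM^{-2}\varphi_{t'}$ equals
\[
\id\ \text{ for }(t,t')=(1,1),\qquad u\mapsto4u\ \text{ for }(\tfrac32,\tfrac43),\qquad u\mapsto u+\tfrac12\ \text{ for }(\tfrac12,2).
\]
Only translations depend on $t,t'$, and these can be made conditional. The stated restriction on $M^{\pm1}$ holds for $|x|\le1/100$.

Every prefix is a composition of factors of two types. At most $C$ factors have moderate size: primitives, partial sums, one partial power of $\mathsf A$ and one partial scaling. The other factors, boundedly many, have size $O(1)$. These bounds hold, for the factors and their inverse Jacobian matrices, on complex $\delta^3$-neighborhoods. By the Cauchy estimates the prefixes are tame once $\sigma\le\delta^C$.
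\end{proof}

\subsection{Zooming}
For a power $\mu\ge\delta^C$ of $\nu$ put $\psi_\mu(y)=\mu(1,\dots,1)+\mu^2y$.

\begin{lem}\label{l:zoom}
For each $g\in\A^+$ there is a word $W$ in $\A$ such that $W\psi_\mu$ approximates $\psi_\mu g$ for $|y|\le\mu^{-1/2}$. If $g=M^{\pm1}$, we also require $1\pm y_1\ge1/4$. The word involves the registers of $g$ and four others. For every prefix $\Phi$, the map $\Phi\psi_\mu$ is $\mu^{-4}$-tame, and it is $O(\mu)$ together with its derivatives.
\end{lem}
\begin{proof}
In the coordinates $\xi=x/\mu$ the word $Q^{1/\mu}$ acts as $Q$, so~\eqref{e:BC} is available there. The commutator of $T_{ac}(F(\xi_b))$ with $E_{cb}$ adds $F(\xi_b)\xi_b$ to $\xi_a$. Thus we can add to $\xi_a$ the polynomial $1-(1-\xi_b)^s$, or $\mu$ times it. As $\xi_b=1+\mu y_b$, this polynomial is $1+O(\mu^{s/2})$. So we can translate $\xi_a$ by $1$ or by $\mu$, and the latter is $\tau_a$ in the chart $\psi_\mu$.

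For $g\in\A$, translate the registers of $g$ by $-1$, using a reference register $b$ not among them. Apply $g$ if it is linear, and $g^{1/\mu^2}$ otherwise. Then translate back. All prefixes keep $\xi$ bounded, and the bounds follow directly from these formulas.
\end{proof}

\section{Cancelling systematic errors}\label{s:errors}
Suppose that each letter $g$ carries a kick $e_g$, the same at every use. The first-order error of $W=g_t\cdots g_1$ is
\[
\E(W)=\sum_i(g_{i-1}\cdots g_1)^*e_{g_i},\qquad\E(W'W)=\E(W)+W^*\E(W').
\]
A \emph{relator} is a word equal to the identity near $0$. Since the kicks of $g$ and $g^{-1}$ are unrelated, even the relator $g^{-1}g$ has an error. If $\rho$ is a relator, then
\begin{equation}\label{e:conj}
\E(W^{-1}\rho W)=\E(W^{-1}W)+W^*\E(\rho).
\end{equation}

We also allow two \emph{states}, with kicks $e_g$ in the first and $e_g'$ in the second. Two more letters, $\fw$ and $\bk$, act as the identity, have their own kicks, and switch the state forward and back. Relators begin and end in the first state. Let $V$ be the space of $m$-jets of vector fields at $0$.

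\begin{lem}\label{l:rigid}
There is a linear function $u\in V$ of $(j^me_g)_{g\in\A}$ with the following property. Let $u'$ be the same function of $(j^me'_g)_{g\in\A}$. Then
\[
j^me_g-(g^*u-u)\quad(g\in\A)\qquad\text{and}\qquad j^me_\fw-(u'-u)
\]
are linear functions, with rational coefficients, of the jets $j^m\E(\rho)$ for finitely many relators $\rho$. For the first expression the relators do not involve $\fw,\bk$.
\end{lem}
\begin{proof}
For the first expression, by finite-dimensional linear algebra over $\mathbb Q$, it suffices to prove the following: if $j^m\E(\rho)=0$ for all relators, then $j^me_g=g^*u-u$ for some $u$. Under this assumption $j^m\E$ is a cocycle on the group $\Gamma$ of germs generated by $\A$. We denote it by $\E$ in this proof.

The maps $D_a$ commute and act diagonally on $V$. After subtracting a coboundary, each $\E(D_a)$ lies in their common fixed space, which consists of the diagonal linear fields.

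Each of the letters $g=E_{ab},Q,M$ is $\exp\xi$ for a monomial field $\xi$ that acts nilpotently on $V$. So $\E(g)=\int_0^1(\exp t\xi)^*\eta\,dt$ for a unique $\eta\in V$. Take $D=D_a^{\pm1}$ with $D^*\xi=\kappa\xi$, $\kappa\in\{1,4\}$. The relation $D^{-1}gD=g^\kappa$ gives
\[
(D^*-\kappa)\eta=\kappa[\xi,\E(D)].
\]
The right side is a multiple of $\xi$, while the left side lies in the other eigenspaces of $D^*$. Hence both vanish. So $\E(D)$ commutes with all the $\xi$, which forces $\E(D)=0$, and $\eta$ has the same weight as $\xi$.

For $E_{ab}$ and $Q$ this means $\eta=\alpha_{ab}\xi$ and $\eta=\alpha_Q\xi$. The relations $[E_{ab},E_{bc}]=E_{ac}$ give $\alpha_{ac}=\alpha_{ab}+\alpha_{bc}$. So the coboundary of a diagonal field removes all $\alpha_{ab}$, and that of a multiple of the Euler field then removes $\alpha_Q$.

For $M$ we have $\eta=x_1\sum_j\alpha_jx_j\partial_j$. Since $M$ commutes with $E_{ab}$ for $a,b\ne1$ and with $T_{23}(x_4)$, we get $\alpha_j=0$ for $j\ne1$. Finally, there is the relation
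\[
[\,T_{23}(1+x_1),\ M^{-1}T_{34}(x_1)M\,]=T_{24}(x_1).
\]
If $M$ is replaced by $x_1/(1+(1+\alpha)x_1)$, its left side becomes $T_{24}(x_1-\alpha x_1^2+\dots)$. So $\alpha_1=0$, and the cocycle vanishes.

Now let $\Delta=j^me_\fw-(u'-u)$. Modulo the errors of $\bk\fw$, of $g^{-1}g$, and of the relators already found (conjugated by $\fw$ for the second state), the error of $g^{-1}\bk g\fw$ equals $\Delta-g^*\Delta$. No non-zero element of $V$ is fixed by $\Gamma$, so these differences determine $\Delta$ linearly.
\end{proof}

The next lemma measures the errors of relators and feeds them back with the opposite sign. Put $\omega=\nu^{m+1}$ and $Z=\omega\cdot\id$. The \emph{auxiliary letters} are $Z^{\pm1}$ and finitely many translations and maps $T_{ab}(c)$ with coefficients $O(\nu)$. They carry kicks too. Let $\|e\|$ be the largest $C^{s+1}$-norm of a kick on a fixed small neighborhood of $0$, where $e_{Z^{-1}}$ is replaced by $Z^*e_{Z^{-1}}$.

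\begin{lem}\label{l:correct}
For each $g\in\A\cup\{\fw\}$ there is a word $\CC(g)$ of bounded length with product $g$ such that
\[
\E(\CC(g))=g^*u'-u+R,\qquad j^mR=O(\nu^{s-2m-1}\|e\|),\qquad\|R\|_{C^{s+1}}=O(\omega^{-1}\|e\|).
\]
Here $u'$ is to be read as $u$ if $g\ne\fw$. The words $\CC(g)$, $g\in\A$, have equal length, begin with $\iota$ and do not contain $\fw,\bk$. All prefixes are $\omega^{-2}$-tame near $0$.
\end{lem}
\begin{proof}
\emph{A basis of $V$.} The jets $j^m\gamma^*\partial_1$, $\gamma\in\Gamma$, span $V$. Indeed, their span is invariant under homotheties by powers of $4$ and under $SL_d(\mathbb Z)$. So it is graded and $SL_d(\mathbb R)$-invariant. It contains the constant fields. Applying the shear $x_1\mapsto x_1+x_2^{j+1}$ to $\partial_2$ shows that it contains $x_2^j\partial_1$. Applying $M$ shows that it contains $x_1x_2^j\partial_1$. The homogeneous fields of a given positive degree form two non-isomorphic irreducible modules, one of which consists of the divergence-free fields. We have reached both.

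Fix a basis $v_i$ of $V$ among these jets. For each $a$ fix a word $\gamma_{i,a}$ with $j^m\gamma_{i,a}^*\partial_a=v_i$.

\emph{Sensors.} For a relator $\rho$ and $\mathbf t\in\nu\{0,\dots,s\}^d$ let $\tau_{\mathbf t}$ be the translation by $\mathbf t$, and put $S=Z^{-1}\tau_{\mathbf t}^{-1}\rho\,\tau_{\mathbf t}Z$. By~\eqref{e:conj},
\begin{equation}\label{e:sensor}
\E(S)(x)=\E(Z^{-1}Z)(x)+\omega^{-1}\bigl(\E(\tau_{\mathbf t}^{-1}\tau_{\mathbf t})(\omega x)+\E(\rho)(\mathbf t+\omega x)\bigr).
\end{equation}
Its leading part is the constant field $\omega^{-1}R(\rho,\mathbf t)$, where
\[
R(\rho,\mathbf t)=\E(\tau_{\mathbf t}^{-1}\tau_{\mathbf t})(0)+\E(\rho)(\mathbf t).
\]
We call these vectors \emph{readings}. Subtracting the reading of the empty word gives $\E(\rho)(\mathbf t)$.

Let $\mathcal J$ be the group of diagonal matrices with entries $\pm1$ and determinant one. Its elements sum to zero. For an index $i$ and a register $b'$, choose $a\ne b'$, put $\gamma=\gamma_{i,a}$ and $T=T_{ab'}(c)$, and form the \emph{block}
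\[
\gamma^{-1}\,(T^{-1}ST)\prod_{J\in\mathcal J\setminus\{1\}}(J^{-1}SJ)\;\gamma .
\]
It is a relator, and its error is
\begin{equation}\label{e:block}
\E(\gamma^{-1}\gamma)+\gamma^*\Bigl(\E(T^{-1}T)+\sum_{J\ne1}\E(J^{-1}J)+\bigl(T^*+\sum_{J\ne1}J^*\bigr)\E(S)\Bigr).
\end{equation}
The leading part of $\E(S)$ contributes exactly $-\omega^{-1}c\,R_{b'}(\rho,\mathbf t)\,v_i$ to the $m$-jet.

\emph{The word.} Let $\mathcal R$ be the following list of relators:
\begin{itemize}
\item those of Lemma~\ref{l:rigid} (with $\fw,\bk$ only if $g=\fw$), the empty word, and $\iota$;
\item $Z^{-1}Z$ and all $\tau_{\mathbf t}^{-1}\tau_{\mathbf t}$, $J^{-1}J$, $\gamma^{-1}\gamma$;
\item for each $\gamma=\gamma_{i,a}$, the product of the words $T^{-1}T$ over all blocks that use this $\gamma$.
\end{itemize}
The size of $\mathcal R$ does not depend on the number of blocks. The word $\CC(g)$ consists of $\iota$, then one block for each $(i,\rho,\mathbf t,b')$ with $\rho\in\mathcal R$, then $g$. The coefficients $c$ of the blocks form a matrix $\mathbf c$, which we now choose.

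By Lemma~\ref{l:rigid}, \eqref{e:sensor} and~\eqref{e:block}, the jet $j^mR$ is expressed through the fields $\E(\rho)$, $\rho\in\mathcal R$. Replace each of these fields by its Taylor polynomial of degree $s$. This changes $j^mR$ by $O(\nu^{s-2m}\|e\|)$. By Lagrange interpolation, the $m$-jets of these polynomials at $0$ and at the points $\mathbf t$ are combinations of the readings with coefficients in $\nu^{-m}\mathbb Q[\nu]$. If $\mathbf R$ is the vector of all readings, then in the basis $v_i$ we get
\[
j^mR=\bigl(\nu^{-m}\Pi(\mathbf c)-\nu^{-m-1}\mathbf c\bigr)\mathbf R,
\]
where $\Pi$ is a matrix-valued polynomial over $\mathbb Q[\nu]$. The equation $\mathbf c=\nu\Pi(\mathbf c)$ has a solution in $\nu\mathbb Q[[\nu]]$, found by iteration. Truncate it at order $s$. This gives the bound on $j^mR$.

The other bound follows from~\eqref{e:sensor}. Each $Z^{-1}$ undoes an earlier $Z$, and at most two such pairs are nested, so the prefixes are tame.
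\end{proof}

\section{The machine}\label{s:machine}
The machine $G=g_I\cdots g_0$ with parameter $\lambda$ is a composition of $O(\lambda)$ operations. The operations $g_0$ and $g_I$ are the identity. Between them come first the \emph{transfers} and then the \emph{main part}. Primes refer to the machine with parameter $\lambda+b$.

Two registers, $z$ and $w$, are set aside. A \emph{site} is a point with $z=w=0$ whose other coordinates are exact digits. Sites are regular for all operations used below.

\subsection{The main part}
There are $n+1$ \emph{stages}, with zooms $\psi_j=\psi_{\mu_j}$, where
\[
\mu_1=\delta\sigma,\qquad\mu_2=\dots=\mu_n=\delta^{1/n},\qquad\mu_{n+1}=\delta^{C_2}.
\]
Put $\Psi=\psi_1\cdots\psi_{n+1}\colon y\mapsto o+\zeta y$. Each stage runs cyclically through a word.

The word of stage $n+1$ is obtained from the list $g'_0,\dots,g'_{I'}$ by applying Lemma~\ref{l:ops} and then Lemma~\ref{l:zoom}. The constant $C_2$ is so large that the latter lemma applies. The first and the last letter of this word are $\iota$.

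The word of a stage $j\le n$ depends on a \emph{target} $g\in\A$. Take $\CC(g)$ followed by $\CC(\fw)$, and call their letters \emph{commands}. Express the auxiliary commands through $\A^+$: use powers of the $D_a$ for $Z^{\pm1}$ and Lemma~\ref{l:ops} for the others. Then apply Lemma~\ref{l:zoom}, leaving $\fw$ and $\bk$ as they are.

We arrange each word as the sequence of leaves of a tree that follows the nesting of its rules. Counts of the next machine are expressed by~\eqref{e:count}. The depth of all trees is one absolute constant. For $j\le n$ the root has one child for each command, and equal commands have equal subtrees. Every other inner vertex has $\ell_j$ children, where
\[
\ell_1=\ell_{n+1}=L,\qquad\ell_2=\dots=\ell_n=\delta^{-1/n}.
\]
Superfluous children are filled with $\iota$. The position $a_j$ of a leaf is stored in $C$ digits, the \emph{counters} of stage $j$.

Let $l_j$ be the leaf at position $a_j$. For $j\le n$ the target is $l_{j+1}$, with $\fw,\bk$ read as $\iota$. The main part does two things.
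\begin{enumerate}
\item It applies $l_1$ to the remainders.
\item It applies a permutation $A_1$ to the counters. Here $A_{n+1}$ moves $a_{n+1}$ to the next leaf, cyclically. For $j\le n$, the permutation $A_j$ applies $A_{j+1}$ if $l_j=\fw$ and $A_{j+1}^{-1}$ if $l_j=\bk$, and then moves $a_j$ to the next leaf.
\end{enumerate}
The positions of $\fw$ and $\bk$ do not depend on the targets, so $A_j$ is well defined.

During one cycle of stage $j$, the stages above it switch back and forth between two consecutive states and end in the second. By induction, the site $0$ is periodic, and its period is the product of the numbers of leaves. This period is moderate, because $\ell_2\cdots\ell_n\le L$. One cycle of stage $j$ approximates $l_{j+1}$ in the chart $\psi_j$. Hence one period approximates $G'$ in the chart $\Psi$.

\paragraph{Realization by operations.}
The vertices of the trees carry finitely many labels, independent of $\lambda$. A leaf label of stage $j+1$ serves as the root label of stage $j$. The table $\Tab$ records the rule of each label and the labels of its children. So the label of the $c$-th child is found by looking up the table and, for the last two rules, by comparing $c$ with a count or with a value of $\Tab$ at two earlier counters.

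Each stage has $C$ registers for its counters, labels and flags. Labels are written into empty registers by shears, and later erased by the inverse shears. Two digits are compared by writing their difference plus $L$ into an empty register and applying a threshold test. A counter $c$ is incremented modulo $\ell$, under a flag $f$, by
\[
f_1\mathrel{+}=f\,[c=\ell-1],\qquad c\mathrel{+}=f-\ell f_1,\qquad f_1\mathrel{-}=f\,[c=0].
\]
Before it is erased, $f_1$ controls the next counter.

To perform $A_j^{\pm1}$ under a forward and a backward flag, proceed as follows. Decrement $a_j$ if the backward flag is up. Find the leaf, using the target $\iota$, and set the two flags of stage $j+1$. Treat that stage, then clear its flags and erase the leaf. Increment $a_j$ if the forward flag is up. The forward flag of stage $1$ is $[w=0]$.

To apply $l_1$, do the following for each $g\in\A$. Raise a flag if $l_1=g$. Move the digits of the registers of $g$, other than $z$ and $w$, to spare registers. Apply $g$ conditionally. Move the digits back and lower the flag. While a spare register holds a moved digit, we say that it belongs to the stage of that digit. Thus, between any two operations, each register belongs to at most one stage.

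This description is not circular. The list of operations uses $\Tab$ only as a primitive. It depends on the depth of the trees, the counts, the number of commands and the codes of the leaves and roots, all of which are fixed beforehand. The trees depend on this list but not on the entries of $\Tab$, since the triple loop of Lemma~\ref{l:ops} refers to the table without listing it. Only then is $\Tab$ defined, as the table of these trees.

\begin{lem}\label{l:blind}
Let $j\le n$, and consider the time interval during which stage $j$ executes one command. In the main part, the letters applied and the digits in all registers not belonging to stage $j$ are determined by three data: the command, the initial state of the stages above $j$, and the time elapsed.
\end{lem}
\begin{proof}
The counters below stage $j$ start from zero and evolve independently of the targets. The counters above it change only if the command is $\fw$ or $\bk$, and then according to a fixed schedule. The flags controlling the $A_i$, $i\ne j$, and the labels above stage $j$ are determined by these counters and this schedule.

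The labels of a stage $i<j$ depend on its target $g$ only while it is at a command of $\CC(g)$ other than the initial $\iota$. At such a moment the stages above $i$ are in the state in which the current cycle of stage $i$ began. This cycle lies in our interval. Indeed, a letter $\fw$ of a lower stage can move stage $i$ ahead of time by only one leaf, and beyond the interval this leaf belongs to the initial $\iota$. So the target is a leaf of stage $i+1$ executed within the interval. The lemma follows by descending induction on $i$.
\end{proof}

\subsection{The transfers}\label{s:transfers}
Write $x=(z,X)$, let $\mathbf e$ be the unit vector of the register $w$, and put $w_i=i/1024$. The \emph{ports} are
\[
\mathbf I=\{0\le z\le\tfrac1{256},\ |X-w_1\mathbf e|\le\sigma\},\qquad
\mathbf O_i=\{|z|\le\tfrac1{256},\ |X-w_i\mathbf e|\le3\sigma\},\quad i=2,3.
\]
The main part is the identity on them. The \emph{slabs} are the parts of $\mathbf I$ where $|z-j\delta|\le\sigma$, $0\le j<L/256$. The \emph{layers} are the parts where $|z-j\delta|<h$.

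The ports of the next machine lie near the site $0$, in the chart $\Psi$. They are recognized by a \emph{fine test}. A chain of flags checks that all counters are zero, beginning with those of stage $n+1$, and then that $[w=0]=1$. Under the last flag we apply $w\mapsto\delta(w-o_w)/\zeta$. The product of this flag with $[w=\delta w_i]$ is the result of the test. After using it we undo the scaling and the chain.

There are three transfers, performed in the following order. All scalings are by powers of $4$, so each takes $O(\lambda)$ conditional letters. To act on the register of the controlling flag, we first move the flag elsewhere.
\begin{description}
\item[Hole.] Raise a flag by $[w=w_1]\sum_j[z=j\delta]$. Under this flag, write the digit $j$ into a dedicated register $x_*$ and subtract $j\delta$ from $z$. Then multiply $z$ by $1/(256\sigma)$ and $x_*$ by $\sigma$, and add $w_2-w_1$ to $w$. Lower the flag by $[w=w_2]$. Each slab is stretched across $\mathbf O_2$.
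\item[Up.] Raise a flag by the fine tests for $w_2$ and $w_3$. Under it apply $z\mapsto(z-o_z)/\zeta$ and add $w_3$ to $w$. Lower it by $[w=w_3]$. In the chart $\Psi$ on the source, this is the map
\begin{equation}\label{e:up}
\mathbf O_2'\cup\mathbf O_3'\to\mathbf O_3,\qquad(z,X)\mapsto(z,\ w_3\mathbf e+o_X+\zeta X).
\end{equation}
\item[Down.] Raise a flag by $[w=w_1]$. Under it apply
\begin{equation}\label{e:down}
(z,X)\mapsto\Psi\bigl(z,\ w_1\mathbf e+(\sigma'/\sigma)(X-w_1\mathbf e)\bigr).
\end{equation}
Lower it by the fine test for $w_1$. The port $\mathbf I$, without its layers, is sent into $\Psi(\mathbf I')$.
\end{description}

The transfers act as the identity near the periodic sites other than $0$, and on the points $\Psi(y)$ with $|y|\le1/100$, $|y_w|\le3\sigma'$. The first flags of the chain depend only on the counters of stage $n+1$, and we assign them to that stage. Along the periodic orbit, all other flags of the transfers vanish except at \emph{exceptional} times, when the counters of stage $n+1$ are all zero. Exceptional times occur only during the first and the last leaf of that stage.

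\section{Renormalization}\label{s:renorm}
A \emph{noisy machine} consists of the maps $g_i\circ(\id+v_i)$. The kick $v_i$ is defined on the $\sigma$-balls around the regular points of $g_i$; for $i=0$ we need only the balls around sites. Let $|v|$ be the supremum of the $C^r$-norms on these balls. A family of kicks on the balls around sites is a \emph{junta of size $\eps$} if
\[
v_i(hc+x)=\sum_{|S|\le k}v_{i,S}(c_S,x),\qquad|v_{i,S}|\le\eps,
\]
where $S$ ranges over sets of registers and $c_S$ denotes their digits.

\begin{defin}
A noisy machine is \emph{admissible} if $|v|\le\delta^{14C_0}$ and, near the sites, $v=v^0+v^1+v^2$, where
\begin{itemize}
\item $|v^0|\le\eps_0=\delta^{20C_0}$;
\item $v^1$ is a junta of size $\eps_1=\delta^{18C_0}$;
\item $v^2$ is a junta of size $\eps_2=\delta^{16C_0}$, and $v^2_i=0$ unless $i\in\{0,I\}$.
\end{itemize}
\end{defin}

Divide the period into consecutive segments, the $i$-th being the one in which stage $n+1$ runs through the word for $g'_i$. Let $z_i$ be the site at which this segment begins.

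\begin{prop}\label{p:renorm}
If $C_0$ and $\lambda$ are large, then every admissible noisy machine induces an admissible noisy machine with parameter $\lambda+b$. Namely, there are charts
\[
\Psi_i=z_i+\Psi\circ(\id+U_i),\qquad|U_i|\le\delta^{14C_0},\qquad\Psi_{I'+1}=\Psi_0,
\]
in which the $i$-th segment acts as $g'_i\circ(\id+v'_i)$, with $v'$ admissible.
\end{prop}

The idea is that $v^0$ produces a term like $v^1$, that $v^1$ produces a term like $v^2$, and that $v^2$ is cancelled.

\begin{proof}
\emph{Step 1: linearization.} Fix a $2\sigma'$-ball around a point in the domain of $g'_i$. Before each operation of the $i$-th segment, its ideal position is a site plus a \emph{frame}
\[
\Phi=\Phi^{(1)}\circ\dots\circ\Phi^{(n+1)},
\]
where $\Phi^{(j)}$ is the current prefix of stage $j$ composed with $\psi_j$. The only exception is at time $0$ inside a fine test, where the component $w$ is rescaled and has size at most $O(\delta\sigma)$.

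By Lemmas~\ref{l:ops}, \ref{l:zoom} and~\ref{l:correct}, each $\Phi^{(j)}$ is $\mu_j^{-C}$-tame, and is $O(\mu_j)$ together with its derivatives. The product of the $\mu_j^{-1}$ is moderate. So all frames are $\delta^{-C}$-tame, and they are $O(\delta\sigma)$ together with their derivatives. The absolute exponent here is the reason for choosing $\mu_j=\delta^{1/n}$.

Replace each kick by its Taylor polynomial of degree $r-1$ at the site. The remainder, composed with a frame, is negligible in $C^r$. This replacement preserves the junta structure, and it makes all norms of the kicks comparable to their $C^r$-norms. The number of operations in a period is moderate. By Lemma~\ref{l:lin}, the kick of $g'_i$ in the charts $z_i+\Psi$ is
\begin{equation}\label{e:sum}
\sum\Phi^*v+O\bigl(\delta^{-C}(\delta^r+\eps_2^2)\bigr),
\end{equation}
the sum being taken over the operations of the segment. Below, ``up to a small error'' means up to a term of the size of this remainder.

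\emph{Step 2: arbitrary kicks produce juntas.} Consider kicks of size $\eps$, which may depend on time in any way. Group~\eqref{e:sum} according to the leaves of stage $n+1$. We obtain $\sum\Theta^*e_\Theta$, where $\Theta$ runs over the maps $\Phi^{(n+1)}$, and each $e_\Theta$ is a smooth field near $0$ of norm $O(\delta^{-C}\eps)$. Since $\Theta$ is $O(\delta)$ with its derivatives, we may replace $e_\Theta$ by its Taylor polynomial of degree $r$, up to a small error.

The word for $g'_i$ involves at most $20$ registers. On these, $\Theta$ depends only on these registers, and on the others it is an affine map of each register separately. Thus the pullback of a monomial of degree at most $r$ depends on at most $k=r+20$ digits. The terms from the fine tests at time $0$ are already polynomials of degree less than $r$, because their frames are affine. So the sum is a junta of size $O(\delta^{-C}\eps)$, up to a small error.

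If the kicks vanish except at exceptional times, then this junta is non-zero only for $i\in\{0,I'\}$.

\emph{Step 3: juntas are cancelled.} Consider $v^1+v^2$. First evaluate its contribution to~\eqref{e:sum} as though the fine tests were inactive at all times. That is, keep at zero the flags not assigned to stage $n+1$, and do not rescale $w$. This changes the sum only at exceptional times, and only for $v^1$, since $v^2$ vanishes inside the transfers. By Step~2, the change is a junta of size $O(\delta^{-C}\eps_1)$ located at $i\in\{0,I'\}$, up to a small error.

Since $n>k$, for each term $v_{i,S}$ there is a stage $j\le n$ to which no register of $S$ belongs just before $g_i$. Assign the term to one such stage. Fix $j$ and keep only the terms assigned to it. Sum them over the time interval of one command of stage $j$, pulling them back to the coordinates in which that command acts. This defines a kick of the command.

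By Lemma~\ref{l:blind}, this kick depends only on the command and on the state $\mathbf a$ of the stages above $j$. The norm $\|e\|$ of these kicks is $O(\delta^{-C}\eps_2)$. So Lemma~\ref{l:correct} applies. A cycle of stage $j$ with target $g$, which takes $\mathbf a$ to $\mathbf a^+$, has error
\[
g^*u_j(\mathbf a^+)-u_j(\mathbf a)+R.
\]
Here $u_j(\mathbf a)$ is a polynomial field that depends only on $\mathbf a$. The field $R$ has moderate norm and, for large $s$, a negligible $m$-jet.

In~\eqref{e:sum} this error is pulled back by $\Phi^{(j+1)}\circ\dots\circ\Phi^{(n+1)}$, which is $O(\delta^{1/n})$ with its derivatives. As $m=rn$, the terms $R$ give a small error. The other terms telescope, again up to a small error. Summing over $j$, we find that the contribution to the kick of $g'_i$ is
\[
(g'_i)^*U_{i+1}-U_i,\qquad U_i=\sum_{j\le n}(\psi_{j+1}\cdots\psi_{n+1})^*u_j(\mathbf a),
\]
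where $\mathbf a$ is the state at the beginning of the $i$-th segment. The fields $U_i$ are polynomials of norm $O(\delta^{-C}\eps_2)$, and $U_{I'+1}=U_0$. Passing to the charts $\Psi_i$ removes this contribution, up to a small error.

\emph{Step 4: the bounds.} Take $C_0$ larger than all absolute exponents above. None of them depends on $r$. We have written $v'$ as a sum of three terms:
\begin{itemize}
\item a junta of size at most $\delta^{-C_0}\eps_0=\delta^{19C_0}$, produced by $v^0$;
\item a junta of size at most $\delta^{-C_0}\eps_1=\delta^{17C_0}$, located at $i\in\{0,I'\}$;
\item a remainder of norm at most $\delta^{-C_0}(\delta^r+\eps_2^2)\le2\delta^{21C_0}$.
\end{itemize}
On the whole domain, \eqref{e:sum} gives $|v'|\le\delta^{-C_0}\eps_2=\delta^{15C_0}$. Since $\delta'/\delta$ is a constant, $v'$ is admissible for large $\lambda$.
\end{proof}

\section{A set of positive measure accumulated by holes}\label{s:holes}
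\begin{proof}[Proof of Proposition~\ref{p:fiber}]
\emph{The map $H_0$.} Fix a large $\lambda_0$, and translate the machine with this parameter to the center of $\Omega$. In the coordinates of the machine, consider the following disjoint closed boxes:
\begin{itemize}
\item the $\sigma$-balls around the periodic sites other than $0$;
\item the $\Psi$-images of $\{|y|\le1/100,\ |y_w|\le3\sigma'\}$, of $\mathbf O_2'$ and of $\mathbf O_3'$;
\item the components of $\mathbf I$ without its layers;
\item the box $\mathbf O_3\cap\{|z|\le1/400\}$.
\end{itemize}
On all boxes but the last, let $G$ be one step of the machine. On the last one, let $G$ be the map $(z,X)\mapsto(512z,\ X-w_3\mathbf e)$ into the coordinates of $Y$; its image misses $\Omega$. Then $G$ is an orientation preserving embedding of a neighborhood of these boxes. By the disc theorem~\cite{Pal} there is an embedding $H_0\colon Y\to\operatorname{int}\Omega$ with $H_0\circ G=\id$ near the boxes.

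If $H$ is $C^r$-close to $H_0$, then $H^{-1}=G\circ(\id+v_0)$ near the boxes, with $v_0$ small in $C^r$. Extend $v_0$ by a cut-off and let the other kicks be zero. We obtain an admissible noisy machine. By Proposition~\ref{p:renorm}, there are admissible noisy machines at all \emph{levels} $j\ge0$, with parameters $\lambda_0+jb$. The operations of each level are realized by orbits of the preceding level, and hence by iterates of $H^{-1}$. We write $\delta_j,h_j,\sigma_j$ for the parameters of level $j$. The $\delta_j$ decrease by a constant factor of at least $16$, and $\sum\delta_j$ is as small as we wish.

\emph{The routes between levels.} We use three maps.
\begin{itemize}
\item The \emph{down map} starts in $\mathbf I$ at level $j$, outside the layers, just after $g_0$. It performs the transfers and the rest of the segment for $g'_0$, and it ends near $\mathbf I$ at level $j+1$.
\item The \emph{hole map} starts in a slab at level $j$, just after $g_0$. It ends at $\mathbf O_2$ at the end of the same step.
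\item The \emph{up map} starts in $\mathbf O_2\cup\mathbf O_3$ at the end of a step of level $j+1$. It performs one step of level $j$ and ends at $\mathbf O_3$ at that level.
\end{itemize}
Along these routes all operations are regular, their number is moderate, and the derivatives of partial compositions and of their inverses are moderate. The kicks and the corrections $U_i$ are at most $\delta_j^{14C_0}$. Taking $C_0$ large for these exponents too, we see that each map is $\delta_j\sigma_j^2$-close in $C^1$ to its ideal version from Section~\ref{s:transfers}.

In particular, use the normalized coordinates $(z,(X-w_1\mathbf e)/\sigma_j)$ on the ports $\mathbf I$. By~\eqref{e:down}, the down map from level $j$ is $\delta_j$-close to the identity in $C^1$. So all compositions of down maps are uniformly close to the identity in $C^1$.

\emph{The set $P$.} Take the central box of half size in the port $\mathbf I$ of level $0$. For a point $x$ in it, let $\rho_j(x)$ be the distance from the $z$-coordinate of its image at level $j$ to $\delta_j\mathbb Z$. Let $P$ consist of the points with $\rho_j\ge10h_j$ for all $j$. The condition at level $j$ removes normalized measure $O(h_j/\delta_j)=O(\delta_j)$. Hence $P$ has positive measure.

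\emph{The holes.} Let $x\in P$. Since $0<\rho_j\le\delta_j$, the positive sequence $4^j\rho_j$ tends to zero. So there are arbitrarily large $j$ such that $\rho_i\ge4\rho_j$ for all $i<j$. For such $j$, take the segment through $x$ in the direction of $z$ with half-length $2\rho_j$.

At each level $i<j$, the $z$-coordinates of its image stay at distance at least $\rho_i-2.2\rho_j>h_i$ from $\delta_i\mathbb Z$. So the whole segment descends to level $j$. There it crosses a slab, because $1.8\rho_j>\rho_j+\sigma_j$.

The hole map turns the crossing piece into a graph of small slope over almost all of $|z|\le1/256$. By~\eqref{e:up}, each up map contracts the slope, adds at most $2\delta_i$ to it, and shortens the range of $z$ by $O(\delta_i)$. After $j$ up maps we have a graph of small slope over $|z|\le1/400$ in the port $\mathbf O_3$ of level $0$. Its image under $H^{-1}$ contains a crossing curve $\gamma$.

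Thus some iterate of $H$ takes $\gamma$ into our segment. The length $4\rho_j$ of the segment is arbitrarily small, which proves Proposition~\ref{p:fiber} and completes the proof of Theorem~\ref{t:main}.
\end{proof}

\begin{thebibliography}{CYZ}
\bibitem[AP]{AP} J.~F.~Alves, V.~Pinheiro, Topological structure of (partially) hyperbolic sets with positive volume, \emph{Trans. Amer. Math. Soc.} 360 (2008).
\bibitem[BC]{BC} M.~Ben-Or, R.~Cleve, Computing algebraic formulas using a constant number of registers, \emph{SIAM J. Comput.} 21 (1992).
\bibitem[BD]{BD} C.~Bonatti, L.~J.~D\'iaz, Persistent nonhyperbolic transitive diffeomorphisms, \emph{Ann. of Math.} 143 (1996).
\bibitem[BDV]{BDV} C.~Bonatti, L.~J.~D\'iaz, M.~Viana, \emph{Dynamics Beyond Uniform Hyperbolicity}, Springer, 2005.
\bibitem[BP]{BP} M.~Brin, Ya.~Pesin, Partially hyperbolic dynamical systems, \emph{Math. USSR Izv.} 8 (1974).
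\bibitem[CYZ]{CYZ} S.~Crovisier, D.~Yang, J.~Zhang, Empirical measures of partially hyperbolic attractors, \emph{Comm. Math. Phys.} 375 (2020).
\bibitem[DRS]{DRS} B.~Durand, A.~Romashchenko, A.~Shen, Fixed-point tile sets and their applications, \emph{J. Comput. System Sci.} 78 (2012).
\bibitem[FH]{FH} A.~Fakhari, A.~J.~Homburg, Thick attractors with intermingled basins, arXiv:2408.00339.
\bibitem[Ga]{Ga} P.~G\'acs, Reliable cellular automata with self-organization, \emph{J. Stat. Phys.} 103 (2001).
\bibitem[GI]{GI} A.~Gorodetski, Yu.~Ilyashenko, Some new robust properties of invariant sets and attractors of dynamical systems, \emph{Funct. Anal. Appl.} 33 (1999).
\bibitem[HPS]{HPS} M.~Hirsch, C.~Pugh, M.~Shub, \emph{Invariant Manifolds}, Lecture Notes in Math. 583, Springer, 1977.
\bibitem[I1]{I1} Yu.~Ilyashenko, Thick attractors of step skew products, \emph{Regul. Chaotic Dyn.} 15 (2010), 328--334.
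\bibitem[I2]{I2} Yu.~Ilyashenko, Thick attractors of boundary preserving diffeomorphisms, \emph{Indag. Math.} 22 (2011).
\bibitem[IN]{IN} Yu.~Ilyashenko, A.~Negut, H\"older properties of perturbed skew products and Fubini regained, \emph{Nonlinearity} 25 (2012).
\bibitem[ISW]{ISW} Y.~Ishai, A.~Sahai, D.~Wagner, Private circuits: securing hardware against probing attacks, \emph{CRYPTO 2003}.
\bibitem[KhV]{KhV} K.~Khodjasteh, L.~Viola, Dynamically error-corrected gates for universal quantum computation, \emph{Phys. Rev. Lett.} 102 (2009).
\bibitem[KV]{KV} V.~Kleptsyn, D.~Volk, Physical measures for nonlinear random walks on interval, \emph{Mosc. Math. J.} 14 (2014).
\bibitem[Mil]{Mil} J.~Milnor, On the concept of attractor, \emph{Comm. Math. Phys.} 99 (1985).
\bibitem[Oku]{Oku} A.~Okunev, Milnor attractors of skew products with the fiber a circle, \emph{J. Dyn. Control Syst.} 23 (2017).
\bibitem[OS]{OS} A.~Okunev, I.~Shilin, On the attractors of step skew products over the Bernoulli shift, arXiv:1703.01763.
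\bibitem[Pal]{Pal} R.~Palais, Extending diffeomorphisms, \emph{Proc. Amer. Math. Soc.} 11 (1960).
\bibitem[PS]{PS} Ya.~Pesin, Ya.~Sinai, Gibbs measures for partially hyperbolic attractors, \emph{Ergodic Theory Dynam. Systems} 2 (1982).
\bibitem[T]{T} D.~Turaev, Maps close to identity and universal maps in the Newhouse domain, \emph{Comm. Math. Phys.} 335 (2015).
\bibitem[V]{V} D.~Volk, Persistent massive attractors of smooth maps, \emph{Ergodic Theory Dynam. Systems} 34 (2014).
\end{thebibliography}
\end{document}
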